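\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\allowdisplaybreaks
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Global stability of sheared magnetic fields with resonant surfaces for the incompressible non-resistive MHD system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a sheared magnetic field $(\beta(x_d),0)$ is asymptotically stable for the viscous and non-resistive MHD system on $\T^d$, $d=2,3$, provided that every horizontal component of $\beta$ has only simple zeros. This covers two-dimensional current sheets across which the field reverses, and three-dimensional fields such as $(\cos x_3,\sin x_3,0)$, whose resonant surfaces are dense. The perturbations are small velocities and small volume preserving deformations of the field. No symmetry or Diophantine condition is imposed, and the shear may be large. The nonlinear magnetic tension is not known to be integrable in time. We control it by using the induction equation to integrate by parts in time, with half a derivative placed on each factor.

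\textbf{Keywords}: MHD system; magnetic shear; global existence; stability.

\textbf{2020 AMS Subject Classification}: 35Q35, 76W05, 76E25.
\end{abstract}

\section{Introduction.}

We study the incompressible MHD system with viscosity and without resistivity on the torus $\T^d=(\R/2\pi\mathbb{Z})^d$, $d\in\{2,3\}$,
\begin{equation}\label{mhd}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=B\cdot\nabla B,\\
\partial_tB+u\cdot\nabla B=B\cdot\nabla u,\\
\dv u=\dv B=0,\\
(u,B)|_{t=0}=(u_0,B_0).
\end{array}\right.
\end{equation}
The unknowns are the velocity $u$, the magnetic field $B$ and the total pressure $p$. The viscosity has been scaled to one. Write a point as $(x_h,z)\in\T^{d-1}\times\T$. Every smooth profile $\beta:\T\to\R^{d-1}$ gives an equilibrium $u=0$, $\bar B=(\beta(z),0)$. We assume that
\begin{equation}\label{H}
|\omega\cdot\beta(z)|+|\omega\cdot\beta'(z)|>0\qquad\text{for all } z\in\T,\ \omega\in\R^{d-1}\setminus\{0\}.
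\end{equation}
For $d=2$ this says that the zeros of $\beta$ are simple, as for the periodic current sheet $\beta=\sin z$. For $d=3$ it says that $\det(\beta,\beta')\neq0$, as for the force-free field $\beta=(\cos z,\sin z)$.

A perturbation with horizontal wave vector $k$ feels no magnetic tension on the \emph{resonant surfaces} $\{k\cdot\beta(z)=0\}$. In three dimensions, under (\ref{H}), every $k\ne0$ has such surfaces and their union is dense. They are the sites of the tearing instability when resistivity is present \cite{FKR}, and of current sheet formation under external forcing when it is absent \cite{HK}. It is therefore natural to ask whether a slightly disturbed sheared field relaxes smoothly under (\ref{mhd}), in the spirit of Moffatt \cite{Mo}.

Most of what is known concerns constant fields. Global small solutions in the plane were constructed by Lin, Xu and Zhang \cite{LXZ}, Ren, Wu, Xiang and Zhang \cite{RWXZ}, and T.~Zhang \cite{Z}. Ding, Pan and Zhu \cite{DPZ} later showed that smallness in $H^2$ suffices. For $\R^3$ we refer to \cite{XZ,AZ}, and for a slab with a transverse field to \cite{TW}. On $\T^3$, resonances have been removed either by a symmetry of the data \cite{PZZ,JXY} or by a Diophantine condition on the field \cite{CZZ}. The work closest to ours is that of Cai, Han and Zhao \cite{CHZ}, who prove the stability of sheared fields in two dimensions. We claim nothing new for two-dimensional profiles without zeros. To our knowledge, no global stability result was available for a profile that changes sign, or for a three-dimensional sheared field whose direction rotates. The purpose of this paper is to settle both cases under (\ref{H}).

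Put
$$D=\beta(z)\cdot\nabla_h,\qquad D'=\beta'(z)\cdot\nabla_h .$$
Since the field is frozen into the fluid, we take $B_0$ to be a deformation of $\bar B$:
\begin{equation}\label{data}
X_0=\mathrm{id}+\eta_0,\qquad \det\nabla X_0=1,\qquad B_0\circ X_0=DX_0=\bar B+D\eta_0 .
\end{equation}
Let $X(t,y)=y+\eta(t,y)$ be the particle trajectories, so that $u\circ X=\eta_t$ and $B\circ X=\bar B+D\eta$. From now on $z$ also denotes the last component of $y$. Let $(\nabla\eta)_{ij}=\partial_j\eta_i$, let $A$ be the cofactor matrix of $I+\nabla\eta$, and let $\Delta_A=\dv(A^\top A\nabla)$. Then (\ref{mhd}) becomes
\begin{equation}\label{lag}
\mathcal{E}+A\nabla p=0,\qquad \det\nabla X=1,\qquad\text{where }\ \mathcal{E}=\eta_{tt}-\Delta_A\eta_t-D^2\eta .
\end{equation}
We have $D\partial_j=\partial_jD-\delta_{jd}D'$, and hence
$$\nabla\eta^\top D^2\eta=D(\nabla\eta^\top D\eta)-\tfrac12\nabla|D\eta|^2+(D'\eta\cdot D\eta)e_d .$$
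This gives, for any $\eta$, the identity
\begin{equation}\label{pull}
\nabla X^\top\mathcal{E}=\eta_{tt}-\Delta\eta_t-D^2\eta-g[\eta]-DG[\eta]+\tfrac12\nabla|D\eta|^2,
\end{equation}
where
\begin{align*}
g[\eta]&=(\Delta_A-\Delta)\eta_t-\nabla\eta^\top(\eta_{tt}-\Delta_A\eta_t)+(D'\eta\cdot D\eta)e_d,\\
G[\eta]&=\nabla\eta^\top D\eta .
\end{align*}
The volume constraint reads $\dv\eta=Q[\eta]$, where
$$Q[\eta]=\dv\eta+1-\det(I+\nabla\eta)$$
has mean zero. It prescribes the gradient part of $\eta$ to be $w[\eta]=\nabla\Delta^{-1}Q[\eta]$.

We now introduce our norms. Let
$$\cH^r=L^2(\T_z;H^r(\T^{d-1})),\qquad \cL^r=C(\T_z;H^r(\T^{d-1})).$$
The letters $T,R$ range over $\{1,2,4,\dots\}$. Put $I_1=[0,2]$ and $I_T=[T/2,2T]$ for $T\ge2$. For a Banach space $E$ and $0\le\theta\le1$, let
$$\|f\|_{W^\theta_\kappa(E)}=\sup_T\,T^\kappa\,\|f(T\,\cdot)\|_{H^\theta(T^{-1}I_T;E)},$$
where $H^\theta$ carries the Sobolev--Slobodeckij norm. Thus $\kappa$ is a decay rate and $\theta$ is a regularity in time. Note that $f\in W^1_\kappa$ if and only if $f\in W^0_\kappa$ and $f_t\in W^0_{\kappa+1}$. For $\sigma\in\{0,\frac18\}$ set
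\begin{align*}
\cY_\sigma&=\big\{G:\ G,\nabla G\in W^{1/2}_{1/2+\sigma}(\cH^2),\ \ G\in W^{1/4}_{3/4+\sigma}(\cH^{5/2})\big\},\\
\cZ_\sigma&=W^{1/2}_{1/2+\sigma}(\cH^2)\cap W^{1/4}_{3/4+\sigma}(\cH^{3/2}),\\
\cX_\sigma&=\big\{\eta:\ \textstyle\int_{\T^d}\eta=0,\ \ \nabla^2\eta\in W^1_\sigma(\cH^2),\ \ \eta_{tt}\in W^0_{1+\sigma}(\cH^2),\\
&\hspace{1.3cm}\nabla_h\eta,\ \partial_z\eta_d\in W^{1/2}_{1/2+\sigma}(\cH^2),\ \ D\eta\in\cY_\sigma,\ \ \nabla_h\eta_d\in\cZ_\sigma\big\}.
\end{align*}
We write $\cX_*,\cY_*,\cZ_*$ when $\sigma=\frac18$. The solution will be found in $\cX$, where
$$\cY=\cY_0\cap W^{1/2}_{5/8}(\cL^2),\qquad \cX=\big\{\eta\in\cX_0:\ \nabla\eta\in W^1_{1/8}(\cL^2),\ D\eta\in\cY\big\}.$$
Each space carries the sum of the indicated norms and is complete. Sobolev embedding in $z$ gives $\cY_*\subset\cY$ and $\cX_*\subset\cX$, and these inclusions hold on each $I_T$ separately.

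\begin{thm}\label{main}
Let $d\in\{2,3\}$ and let $\beta\in C^\infty(\T;\R^{d-1})$ satisfy (\ref{H}). There are constants $\varepsilon_0,C>0$, depending only on $\beta$, with the following property. Let $u_0,\eta_0$ be smooth with mean zero, let $\dv u_0=0$, let (\ref{data}) hold, and suppose that
$$\varepsilon:=\|u_0\|_{H^5}+\|\eta_0\|_{H^5}\le\varepsilon_0 .$$
Then (\ref{mhd}) has a unique global smooth solution. For all $t\ge0$,
\begin{gather}
\|u(t)\|_{H^1}+\|B(t)-\bar B\|_{H^1}\le C\varepsilon,\label{r1}\\
\|B(t)-\bar B\|_{L^\infty}+\int_t^\infty\|\nabla u\|_{L^\infty}\,ds\le C\varepsilon(1+t)^{-1/8},\label{r2}
\end{gather}
and for all $t\ge1$,
\begin{equation}\label{r3}
\frac1t\int_t^{2t}\Big(t^2\|u\|_{H^2}^2+t^{3/2}\|B-\bar B\|_{L^2}^2+t\,\|B-\bar B\|_{H^1}^2\Big)ds\le C\varepsilon^2 .
\end{equation}
\end{thm}

\begin{rem}
The choice $\eta_0=0$ allows an arbitrary small velocity with $B_0=\bar B$. The mean zero conditions can be arranged by a Galilean transformation and a translation. A condition of the form (\ref{data}) is necessary for (\ref{r2}). Indeed, if $u$ has mean zero and $\nabla u\in L^1_tL^\infty$, then its flow converges in $C^1$ to a volume preserving diffeomorphism. If also $B(t)\to\bar B$ uniformly, then $B_0$ is the image of $\bar B$ under the inverse of that diffeomorphism.
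\end{rem}

\begin{rem}\label{idea}
Our starting point is the method of T.~Zhang \cite{Z} for a constant field in $\R^2$. It combines anisotropic interpolation, an exchange of derivatives through $\dv u=0$, and the use of the transport equation to turn a term that is not integrable in time into a time derivative. These ideas enter here as follows.
\begin{description}
\item[(1)] Near a resonance the tension controls no derivative by itself. Interpolating between $D$ and $\partial_z$ recovers horizontal derivatives; see (\ref{unc}) and Lemma \ref{interp}.
\item[(2)] Incompressibility turns Hardy's inequality into a better bound for the vertical displacement; see (\ref{hardy}). We need this to handle the volume constraint.
\item[(3)] The term $g$ decays like $t^{-9/8}$, but for $G$ and $\nabla G$ we only have the rates $t^{-7/8}$ and $t^{-5/8}$. In the energy identity, $DG$ contributes
$$-\int\!\!\int G\cdot D\eta_t\,dy\,dt ,$$
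and $D\eta_t=\partial_t(B\circ X)$ by the induction equation. A full integration by parts in time, as in \cite{Z}, brings back $D\eta_t$ through $G_t$. We therefore move only half of the derivative, and pair $G$ with $D\eta$ in $H^{1/2}_t$. Half derivatives in time are a classical device for parabolic equations \cite{Ka}. We implement this step with the Laplace transform in Section \ref{S3}.
\end{description}
\end{rem}

\begin{rem}
The exponents correspond to a layer of width $t^{-1/4}$ around each resonant surface. We do not claim that they are optimal for smooth data, nor that higher derivatives in $z$ are bounded uniformly in time. Degenerate zeros of $\omega\cdot\beta$ and unbounded domains are not treated.
\end{rem}

\textbf{Notation.} We write $a\lesssim b$ for $a\le Cb$, with $C$ depending only on $\beta$. The horizontal mean of $f$ is $\Pi f$, and $\tilde f=f-\Pi f$. The orthogonal projection onto divergence free fields of mean zero is $P$. It commutes with $\Pi$ and with derivatives, and annihilates gradients and constants. We shall often use the elementary inequality
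\begin{equation}\label{agmon}
\|f\|_{\cL^r}^2\lesssim\|f\|_{\cH^r}\|\nabla f\|_{\cH^r}\qquad\text{if }\textstyle\int_{\T^d}f=0 .
\end{equation}

\section{Estimates for the nonlinear terms}\label{S2}

This section shows that $g$, $G$ and $w$ gain the factor $t^{-1/8}$ over the corresponding linear quantities. Since $d-1\le2$, multiplication by $H^2(\T^{d-1})$ is bounded on $H^r(\T^{d-1})$ for $0\le r\le2$. Hence $\cL^2$ is an algebra and
\begin{equation}\label{slice}
\cL^2\cdot\cH^r\subset\cH^r\quad(0\le r\le2),\qquad \cL^{3/2}\cdot\cH^2\subset\cH^{3/2}.
\end{equation}
We first record the product rule in time.

\begin{lem}\label{prod}
Suppose that a bounded bilinear product $E_1\times E_2\to E_3$ is given. If $\frac12<\theta_1\le1$ and $0\le\theta_2\le\theta_1$, then
$$W^{\theta_1}_{\kappa_1}(E_1)\cdot W^{\theta_2}_{\kappa_2}(E_2)\subset W^{\theta_2}_{\kappa_1+\kappa_2}(E_3).$$
Moreover $W^{1/2}_{\kappa_1}(E_1)\cdot W^{1/2}_{\kappa_2}(E_2)\subset W^0_{\kappa_1+\kappa_2}(E_3)$. Both inclusions come with the corresponding norm bounds.
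\end{lem}

\begin{proof}
After rescaling we work on a fixed interval. The second claim follows from $H^{1/2}\subset L^4$. If $\theta_2=0$ or $\theta_2>\frac12$, the first follows from $H^\theta\subset L^\infty$ for $\theta>\frac12$ and the Leibniz rule for differences or derivatives.

Let $0<\theta_2\le\frac12$, and let $\delta_h$ be the difference with step $h$. The only term that needs attention is $(\delta_hf_1)f_2$. Choose $2<\ell<\infty$ with $\frac12-\theta_2\le\frac1\ell<\theta_1-\theta_2$. Then $f_2\in L^\ell$. Also $\delta_hf_1$ is $O(|h|^{\theta_1})$ in $L^2$ and $O(|h|^{\theta_1-1/2})$ in $L^\infty$. By H\"older's inequality, $\|(\delta_hf_1)f_2\|_{L^2}=O(|h|^{\theta_1-1/\ell})$. This suffices, since $\theta_1-1/\ell>\theta_2$.
\end{proof}

\begin{lem}\label{interp}
For $\eta\in\cX$,
$$\|\nabla\tilde\eta\|_{W^{3/4}_{1/4}(\cH^{5/2})}+\|\nabla_h\eta\|_{W^{5/8}_{3/8}(\cL^{3/2})}\lesssim\|\eta\|_{\cX}.$$
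\end{lem}

\begin{proof}
Extend $\eta(T\cdot)$ to $\R$ by reflection and a cutoff, and take the Fourier transform in all variables. Let $\tau$ be the time frequency, $\xi$ the space frequency and $k$ its horizontal part. From
$$\langle\tau\rangle^{3/2}|k||\xi|^2=\big(\langle\tau\rangle^{1/2}|k|\big)\big(\langle\tau\rangle|\xi|^2\big)$$
and the Cauchy--Schwarz inequality we get
$$\|\nabla\tilde\eta(T\cdot)\|^2_{H^{3/4}\cH^{5/2}}\lesssim\|\nabla_h\eta(T\cdot)\|_{H^{1/2}\cH^2}\|\nabla^2\eta(T\cdot)\|_{H^1\cH^2}\lesssim T^{-1/2}\|\eta\|_\cX^2 .$$
This is the first bound. It implies $\nabla\nabla_h\eta\in W^{3/4}_{1/4}(\cH^{3/2})$, while $\nabla_h\eta\in W^{1/2}_{1/2}(\cH^{3/2})$ by definition. Apply (\ref{agmon}) to $\nabla_h\eta$ and to its time differences, and use the Cauchy--Schwarz inequality in the Slobodeckij integral. The two regularities average to $\frac58$ and the two rates average to $\frac38$.
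\end{proof}

The main estimate of this section is the following.

\begin{lem}\label{key}
If $\eta,\eta'$ lie in the unit ball of $\cX$, then
\begin{multline}\label{lip}
\|g[\eta]-g[\eta']\|_{W^0_{9/8}(\cH^2)}+\|G[\eta]-G[\eta']\|_{\cY_*}+\|w[\eta]-w[\eta']\|_{\cX_*}\\
\lesssim(\|\eta\|_\cX+\|\eta'\|_\cX)\|\eta-\eta'\|_\cX .
\end{multline}
\end{lem}

Its proof uses three multiplier bounds, which we verify at the end of the section.

\begin{lem}\label{mult}
Let $\eta\in\cX$. Let $m$ be a component of $\nabla\eta$ and $m'$ a component of $\nabla_h\eta$. Then
\begin{align}
\|mG\|_{\cY_*}&\lesssim\|\eta\|_\cX\|G\|_{\cY},\label{ma}\\
\|mf\|_{\cZ_*}&\lesssim\|\eta\|_\cX\|f\|_{\cZ_0},\label{mb}\\
\|m'f\|_{\cZ_*}&\lesssim\|\eta\|_\cX\|f\|_{W^{1/2}_{1/2}(\cH^2)}.\label{mc}
\end{align}
\end{lem}

\noindent\textbf{Proof of Lemma \ref{key}.}
We do not assume that $\det\nabla X=1$. All expressions below are finite sums of multilinear forms of degree at least two in $\eta$, and each factor is estimated by its own $\cX$ norm. It is therefore enough to show that each expression lies in the asserted space; the same estimates then give (\ref{lip}). Since $\cY_*\subset\cY$ and $\cZ_*\subset\cZ_0$, the bounds (\ref{ma}) and (\ref{mb}) can be iterated.

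\emph{The terms $g$ and $G$.} Since $D\eta\in\cY$, (\ref{ma}) gives $G\in\cY_*$. Up to further factors $\nabla\eta\in W^1_{1/8}(\cL^2)$, the terms of $g$ are of the following types:
\begin{align*}
\nabla\eta\,\nabla^2\eta_t,\quad\nabla\eta\,\eta_{tt}&\ \in\ W^1_{1/8}(\cL^2)\cdot W^0_1(\cH^2),\\
\nabla^2\eta\,\nabla\eta_t&\ \in\ W^1_0(\cH^2)\cdot W^0_{9/8}(\cL^2),\\
D'\eta\cdot D\eta&\ \in\ W^{1/2}_{1/2}(\cH^2)\cdot W^{1/2}_{5/8}(\cL^2).
\end{align*}
By Lemma \ref{prod} and (\ref{slice}), they all belong to $W^0_{9/8}(\cH^2)$.

\emph{The term $Q$.} We have
$$Q=-\sum_{i<j}(\partial_i\eta_i\,\partial_j\eta_j-\partial_i\eta_j\,\partial_j\eta_i)-\det\nabla\eta,$$
where the last term is present only for $d=3$. The monomials $\partial_i\eta_d\,\partial_z\eta_i$, $i<d$, are covered by (\ref{mb}), because $\nabla_h\eta_d\in\cZ_0$. Every other monomial contains one factor from $\nabla_h\eta$ and a second factor from $\nabla_h\eta$ or $\partial_z\eta_d$. These are covered by (\ref{mc}) and (\ref{mb}). Hence $Q\in\cZ_*$. In addition, each term of $\nabla Q$ has one factor $\nabla^2\eta$ and at least one factor $\nabla\eta$, so $\nabla Q\in W^1_{1/8}(\cH^2)$.

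\emph{The term $w$.} Write $w=\nabla q$ with $q=\Delta^{-1}Q$. By inspection of the symbols, $\nabla^2\Delta^{-1}$ is bounded on all our $\cH^r$-based spaces, and $\nabla\Delta^{-1}$ maps $\cZ_*$ into $\cY_*$. Therefore
\begin{equation}\label{wb}
w\in\cY_*,\qquad\nabla w\in\cZ_*,\qquad\nabla^2w\in W^1_{1/8}(\cH^2).
\end{equation}
It remains to bound $w_{tt}$ and $Dw$. The Piola identity $\sum_j\partial_jA_{ij}=0$ gives
\begin{equation}\label{piola}
\partial Q=\dv\big((I-A^\top)\partial\eta\big),\qquad\partial\in\{\partial_t,\partial_1,\dots,\partial_{d-1}\}.
\end{equation}
Thus
$$w_{tt}=\nabla\Delta^{-1}\dv\big((I-A^\top)\eta_{tt}-A_t^\top\eta_t\big).$$
By Poincar\'e's inequality, $\eta_t$ and $\eta_{tt}$ both lie in $W^0_1(\cH^2)$, so $\eta_t\in W^1_0(\cH^2)$. Since $A_t\in W^0_{9/8}(\cL^2)$, we obtain $w_{tt}\in W^0_{9/8}(\cH^2)$.

Next, (\ref{piola}) gives
$$DQ=\dv\big((I-A^\top)D\eta\big)-r,\qquad r=(e_d-Ae_d)\cdot D'\eta .$$
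The last column $Ae_d$ of the cofactor matrix involves only horizontal derivatives. So each monomial of $r$ has two factors from $\nabla_h\eta$, and $r\in\cZ_*$ by (\ref{mc}) and (\ref{mb}). Commuting $D$ with $\Delta$ and with $\nabla$, we find
\begin{align*}
\Delta Dq&=\dv\big((I-A^\top)D\eta\big)+f,\qquad f=-r+2D'w_d+\beta''\cdot w_h,\\
Dw&=\nabla Dq-(\beta'\cdot w_h)e_d .
\end{align*}
Here $(I-A^\top)D\eta\in\cY_*$ by (\ref{ma}), and $f\in\cZ_*$ by (\ref{wb}) and $\cY_*\subset\cZ_*$. It follows that $\nabla Dq\in\cY_*$, and then that $Dw\in\cY_*$. Hence $w\in\cX_*$.
\hfill$\square$\medskip

\noindent\textbf{Proof of Lemma \ref{mult}.}
Recall that $m\in W^1_{1/8}(\cL^2)$ and $\nabla m\in W^1_0(\cH^2)$. Lemma \ref{prod} and (\ref{slice}) give (\ref{mb}) at once. They also give the $W^{1/2}_{5/8}(\cH^2)$ part of (\ref{mc}). For the other part we use Lemma \ref{interp}:
$$m'f\in W^{5/8}_{3/8}(\cL^{3/2})\cdot W^{1/2}_{1/2}(\cH^2)\subset W^{1/2}_{7/8}(\cH^{3/2})\subset W^{1/4}_{7/8}(\cH^{3/2}).$$

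For (\ref{ma}), we have
$$mG,\ m\nabla G\in W^1_{1/8}(\cL^2)\cdot W^{1/2}_{1/2}(\cH^2),\qquad G\nabla m\in W^1_0(\cH^2)\cdot W^{1/2}_{5/8}(\cL^2).$$
So $mG$ and $\nabla(mG)$ lie in $W^{1/2}_{5/8}(\cH^2)$. Now split the product in the horizontal Fourier variables as $mG=\Lambda_1(m,G)+\Lambda_2(m,G)$. Here $\Lambda_1$ collects the terms in which the frequency of $m$ is not larger than that of $G$, and $\Lambda_2$ collects the rest. Thus $\Lambda_2$ involves only $\tilde m$. The Fourier coefficients of an $H^2(\T^{d-1})$ function are summable, so Young's inequality shows that
$$\Lambda_1:\cL^2\times\cH^{5/2}\to\cH^{5/2},\qquad\Lambda_2:\cH^{5/2}\times\cL^2\to\cH^{5/2}$$
are bounded. We apply Lemma \ref{prod} to $\Lambda_1$ on $W^1_{1/8}(\cL^2)\times W^{1/4}_{3/4}(\cH^{5/2})$. Using Lemma \ref{interp}, we apply it to $\Lambda_2$ on $W^{3/4}_{1/4}(\cH^{5/2})\times W^{1/2}_{5/8}(\cL^2)$. In both cases the result lies in $W^{1/4}_{7/8}(\cH^{5/2})$.
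\hfill$\square$\medskip

\section{Estimates for the linearized system}\label{S3}

We now consider
\begin{equation}\label{lin}
\zeta_{tt}-\Delta\zeta_t-PD^2\zeta=P(g+DG),\qquad P\zeta=\zeta,
\end{equation}
with given sources $g$ and $G$. We begin with a single horizontal mode $k\in\mathbb{Z}^{d-1}\setminus\{0\}$. On this mode $\nabla=(ik,\partial_z)$ and $D=iF$, where $F(z)=k\cdot\beta(z)$. In the next two lemmas $\|\cdot\|$ is the norm of $L^2(\T_z)$, and all constants are independent of $k$.

The first inequality below is a standard uncertainty principle, familiar from the study of shear flows; see for example \cite{BC}. The second is a form of Hardy's inequality.

\begin{lem}\label{ineq}
For $v\in H^1(\T;\mathbb{C}^d)$,
\begin{equation}\label{unc}
|k|\,\|v\|^2\lesssim\|Fv\|\,\|\nabla v\| .
\end{equation}
If in addition $ik\cdot v_h+\partial_zv_d=0$, then
\begin{equation}\label{hardy}
\|v_d\|\lesssim\|Fv\| .
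\end{equation}
\end{lem}

\begin{proof}
By (\ref{H}) and compactness, $|k|^2\lesssim F^2+(F')^2$. Also $|F|+|F'|+|F''|\lesssim|k|$. For a scalar function $f$, integration by parts gives
$$\int(F')^2|f|^2=-\int FF''|f|^2-2\operatorname{Re}\int FF'\,\bar f\,\partial_zf .$$
Consequently
$$|k|\,\|f\|^2\lesssim\int|F|\,|f|\,(|f|+|\partial_zf|).$$
Attaching $F$ to the first factor gives (\ref{unc}), since $|k|\ge1$. Attaching it to the second gives $|k|\|f\|\lesssim\|Ff\|+\|F\partial_zf\|$. For $f=v_d$ we have $\|F\partial_zv_d\|\le|k|\|Fv\|$, and (\ref{hardy}) follows.
\end{proof}

\begin{lem}\label{res}
There is $\delta>0$ with the following property. Let $\lambda\in\Sigma=\{\lambda\ne0:|\arg\lambda|\le\frac\pi2+\delta\}$, $g\in L^2$ and $G\in H^1$. Then the equation
$$\lambda^2\zeta-\lambda\Delta\zeta+P(F^2\zeta)=P(g+iFG)$$
has a unique divergence free solution $\zeta\in H^2$, and the solution operator is holomorphic in $\lambda$. With $\mu=|\lambda|$,
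\begin{equation}\label{resb}
\mu^2\|\zeta\|+\mu\|\nabla^2\zeta\|+\mu^{1/2}\big(|k|\|\zeta\|+\|\nabla(F\zeta)\|\big)+\mu^{1/4}|k|^{1/2}\|F\zeta\|\lesssim S,
\end{equation}
where $S=\|g\|+\mu^{1/2}\|\nabla G\|+\mu^{1/4}|k|^{1/2}\|G\|$.
\end{lem}

\begin{proof}
The field $v=\lambda\zeta$ has to solve
\begin{equation}\label{veq}
\lambda v-\Delta v+\lambda^{-1}P(F^2v)=P(g+iFG).
\end{equation}
Put
$$n_0=\|\nabla v\|^2,\qquad n_1=\mu\|v\|^2,\qquad n_2=\mu^{-1}\|Fv\|^2,\qquad\|v\|_\lambda^2=n_0+n_1+n_2 .$$
With $\phi=\arg\lambda$, the quadratic form of (\ref{veq}) on divergence free fields is
$$\mathfrak{a}(v)=n_0+(n_1+n_2)\cos\phi+i(n_1-n_2)\sin\phi .$$
We claim that $|\mathfrak{a}(v)|\gtrsim\|v\|_\lambda^2$. This is clear if $|\phi|\le\pi/4$. For the other angles, let $M=\max|\beta|$ and $\delta=\min(\frac12,\frac1{4M})$. Since $|k|\ge1$, we have $n_1n_2\le M^2n_0^2$, and therefore
$$n_1+n_2\le|n_1-n_2|+2Mn_0\le\sqrt2\,|\operatorname{Im}\mathfrak{a}|+2Mn_0 .$$
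It follows that
$$\operatorname{Re}\mathfrak{a}\ge n_0-\delta(n_1+n_2)\ge\tfrac12n_0-|\operatorname{Im}\mathfrak{a}|,$$
which proves the claim. The Lax--Milgram lemma gives existence, uniqueness and holomorphy. The equation itself gives $v\in H^2$.

By (\ref{unc}), every $f\in H^1$ satisfies
\begin{equation}\label{unc2}
\|f\|\lesssim\mu^{1/4}|k|^{-1/2}\|f\|_\lambda .
\end{equation}
Testing (\ref{veq}) with $v$ yields
$$\|v\|_\lambda^2\lesssim\|g\|\|v\|+\|G\|\|Fv\|\le\|g\|\|v\|+\mu^{1/2}\|G\|\|v\|_\lambda .$$
The factor $\mu^{1/2}$ here is the half derivative in time of Remark \ref{idea}. We bound $\|v\|$ once by (\ref{unc2}) and once by $|k|^{-1}\|v\|_\lambda$. This gives
\begin{equation}\label{v1}
\|v\|_\lambda\lesssim\mu^{1/4}|k|^{-1/2}S,\qquad|k|\|v\|_\lambda\lesssim S .
\end{equation}
The first of these bounds and (\ref{unc2}) imply
\begin{equation}\label{v2}
|k|\|v\|\lesssim\mu^{1/2}S,\qquad|k|^{1/2}\|Fv\|\lesssim\mu^{3/4}S .
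\end{equation}

The field $v'=\partial_zv$ is divergence free. It is a weak solution of (\ref{veq}) with right-hand side
$$P\big(\partial_zg+iF\partial_zG+iF'G-2\lambda^{-1}FF'v\big).$$
Testing with $v'$ gives
$$\|v'\|_\lambda^2\lesssim\|g\|\|\partial_zv'\|+\|\partial_zG\|\|Fv'\|+|k|\|G\|\|v'\|+\mu^{-1}|k|\|v\|\|Fv'\| .$$
Each term is $\lesssim S\|v'\|_\lambda$. For the third we use (\ref{unc2}), and for the fourth we use (\ref{v2}). Hence $\|v'\|_\lambda\lesssim S$. Together with (\ref{v1}) and (\ref{v2}), this gives
$$\|\nabla^2v\|\lesssim S,\qquad\|\nabla(Fv)\|\lesssim\mu^{1/2}S .$$
Finally, $\mu\|v\|\lesssim S$. For $\mu\le1$ this follows from (\ref{v2}). For $\mu\ge1$ it follows from (\ref{veq}), since $\|F^2v\|\lesssim\|\nabla^2v\|$ and $\|FG\|\lesssim\|\nabla G\|$. Dividing these bounds by $\mu$ gives (\ref{resb}).
\end{proof}

We return to the time variable. The horizontal mean feels no tension, so it need not return to its initial position. We therefore prescribe $\Pi\zeta$ at $t=\infty$ instead of at $t=0$.

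\begin{lem}\label{linear}
Let $\zeta_0=P\zeta_0$ and $\zeta_1=P\zeta_1$. Suppose that
$$N=\|\nabla^2\tilde\zeta_0\|_{\cH^2}+\|\nabla^2\zeta_1\|_{\cH^2}+\|g\|_{W^0_{9/8}(\cH^2)}+\|G\|_{\cY_*}<\infty .$$
Then (\ref{lin}) has a solution $\zeta$, depending linearly on $(\tilde\zeta_0,\zeta_1,g,G)$, such that
$$\tilde\zeta(0)=\tilde\zeta_0,\qquad\zeta_t(0)=\zeta_1,\qquad\lim_{t\to\infty}\Pi\zeta(t)=0,\qquad\|\zeta\|_\cX\lesssim N .$$
\end{lem}

\begin{proof}
We may assume that $N=1$.

\emph{The horizontal mean.} Since $\Pi D=0$, the field $\bar v=\Pi\zeta_t$ must solve
$$\bar v_t-\partial_z^2\bar v=\Pi Pg,\qquad\bar v(0)=\Pi\zeta_1 .$$
It is horizontal and has mean zero on $\T$. Consider an interval $I_T$. The part of the source located in $t\ge T/4$ is controlled by $L^2$ maximal regularity for the heat equation. For $T\ge2$, the data and the rest of the source contribute an amount that is exponentially small in $T$. For $T=1$ we use maximal regularity directly. Hence $\bar v_t$ and $\partial_z^2\bar v$ are bounded in $W^0_{9/8}(L^2)$. We set
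$$\Pi\zeta(t)=-\int_t^\infty\bar v\,ds .$$
Then $\Pi\zeta\in W^1_{1/8}(H^2)$, and so $\|\Pi\zeta\|_{\cX_*}\lesssim1$.

\emph{Decomposition of the source.} From now on all fields have zero horizontal mean. Take a smooth dyadic partition $1=\sum_R\chi_R$ on $[0,\infty)$. We require that $\chi_R$ is supported in $I_R$, that $\chi_1=1$ on $[0,1]$, and that $\chi_R(R\,\cdot)$ is a fixed function for $R\ge2$. Let $\zeta^\flat=\chi_1(t)(\zeta_0+t\zeta_1)$, so that $\|\zeta^\flat\|_{\cX_*}\lesssim1$. Put
$$(g_R,G_R)=\chi_R(g,G)\quad(R\ge2),\qquad G_1=0,$$
$$g_1=\chi_1(g+DG)-(\partial_t^2-\Delta\partial_t-D^2)\zeta^\flat ,$$
and extend all these by zero to $t<0$. Then
\begin{equation}\label{src}
\begin{gathered}
\|g_R(R\,\cdot)\|_{L^2(\R;\cH^2)}\lesssim R^{-9/8},\qquad\|\nabla G_R(R\,\cdot)\|_{H^{1/2}(\R;\cH^2)}\lesssim R^{-5/8},\\
\|G_R(R\,\cdot)\|_{H^{1/4}(\R;\cH^{5/2})}\lesssim R^{-7/8}.
\end{gathered}
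\end{equation}

Let a hat denote the Laplace transform in time. Define $\hat\zeta_R(\lambda)$ by applying Lemma \ref{res} to $(\hat g_R,\hat G_R)$ on each mode. By (\ref{resb}) and the Paley--Wiener theorem, its inverse transform $\zeta_R$ is locally $H^2$ in time and vanishes to the left of $I_R$. It solves (\ref{lin}) with sources $(g_R,G_R)$. So the locally finite sum $\zeta=\zeta^\flat+\sum_R\zeta_R$ solves our problem. Only the indices $R\le2T$ contribute on $I_T$.

Each component of the $\cX_\sigma$ norm has the form $\|\cO\zeta\|_{W^\theta_{1-\theta+\sigma}(E)}$, according to the following list:
$$\begin{array}{c|c|c}
\cO\zeta&E&\theta\\ \hline
\zeta_{tt}&\cH^2&0\\
D\zeta&\cH^{5/2}&1/4\\
\nabla_h\zeta_d&\cH^{3/2}&1/4\\
\nabla_h\zeta,\ \partial_z\zeta_d,\ D\zeta,\ \nabla D\zeta&\cH^2&1/2\\
\nabla^2\zeta&\cH^2&1
\end{array}$$
Use (\ref{resb}), (\ref{hardy}) and $\partial_z\zeta_d=-\dv_h\zeta_h$, and sum over $k$. For every line of the list and every $\lambda\in\Sigma$ we obtain
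\begin{equation}\label{symb}
\mu^\theta\|\widehat{\cO\zeta_R}\|_E\lesssim\|\hat g_R\|_{\cH^2}+\mu^{1/2}\|\nabla\hat G_R\|_{\cH^2}+\mu^{1/4}\|\hat G_R\|_{\cH^{5/2}} .
\end{equation}
For $\zeta_{tt}$, the left-hand side is understood as $\|\lambda^2\hat\zeta_R\|_{\cH^2}$.

\emph{Recent sources: $T/4\le R\le2T$.} We apply Plancherel's theorem on the line $\lambda=(1+i\tau)/T$, where $\mu=\langle\tau\rangle/T$. After rescaling, the weight $e^{-t/T}$ is a fixed smooth positive function on the bounded intervals involved. So (\ref{symb}) and (\ref{src}) give
\begin{align*}
\|\cO\zeta_R(T\cdot)\|_{H^\theta(T^{-1}I_T;E)}&\lesssim T^\theta\big(T^{-9/8}+T^{-1/2}T^{-5/8}+T^{-1/4}T^{-7/8}\big)\\
&\lesssim T^{\theta-9/8}.
\end{align*}
These are the $\cX_*$ bounds on $I_T$, and they imply the $\cX$ bounds there. There are at most four such $R$.

\emph{Old sources: $R\le T/8$.} For $t\in I_T$ the source is supported in $[0,2R]\subset[0,t/2]$. By (\ref{src}), the $L^1_t$ norms of $g_R$, $\nabla G_R$ and $G_R$, in the respective spaces, are $O(R^{-1/8})$, $O(R^{3/8})$ and $O(R^{1/8})$. Let $\Gamma$ be the boundary of $\Sigma\cap\{|\lambda|\ge1/T\}$. We may move the inversion contour to $\Gamma$: by (\ref{resb}), the integrand $e^{\lambda t}\hat\zeta_R$ is $O(|\lambda|^{-3/2})$ between the two contours, with exponential decay as $\operatorname{Re}\lambda\to-\infty$. For $j=0,1$, (\ref{symb}) then gives
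\begin{align}
\|\partial_t^j\cO\zeta_R(t)\|_E&\lesssim\int_\Gamma e^{t\operatorname{Re}\lambda/2}\mu^{j-\theta}\big(R^{-1/8}+\mu^{1/2}R^{3/8}+\mu^{1/4}R^{1/8}\big)|d\lambda|\nonumber\\
&\lesssim T^{\theta-1-j}R^{-1/8}.\label{far}
\end{align}
Hence $\zeta_R$ satisfies the $\cX_0$ bounds on $I_T$ with constant $CR^{-1/8}$.

For the two remaining norms of $\cX$, note that (\ref{agmon}) implies
$$\|\nabla\zeta\|_{\cL^2}\lesssim\|\nabla_h\zeta\|_{\cH^2}^{1/4}\|\nabla^2\zeta\|_{\cH^2}^{3/4},\qquad\|D\zeta\|_{\cL^2}\lesssim\|D\zeta\|_{\cH^2}^{1/2}\|\nabla D\zeta\|_{\cH^2}^{1/2}.$$
With (\ref{far}), this gives
$$\|\partial_t^j\nabla\zeta_R\|_{\cL^2}\lesssim T^{-1/8-j}R^{-1/8},\qquad\|\partial_t^jD\zeta_R\|_{\cL^2}\lesssim T^{-5/8-j}R^{-1/8}.$$
These are the required rates. Summing over dyadic $R$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S4}

We use the standard local theory. It is proved by the energy method, in the same way on $\T^d$ as on $\R^d$; see \cite{FMRR}.

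\begin{thm}\label{local}
For smooth divergence free data, (\ref{mhd}) has a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\|(u,B)(t)\|_{H^3}$ is unbounded as $t\to T^*$.
\end{thm}

\noindent\textbf{Proof of Theorem \ref{main}.}

\emph{Step 1. Relabeling.} For $a\in H^2(\T;\R^{d-1})$ let $\Psi_a(y)=(y_h-a(z),z)$. This map preserves volume, and $D(f\circ\Psi_a)=(Df)\circ\Psi_a$. So $X_0\circ\Psi_a$ defines through (\ref{data}) the same field $B_0$ as $X_0$. We use this freedom to choose labels in which $\Pi\eta_h$ vanishes at $t=\infty$. Put $v_0=u_0\circ X_0$, which has mean zero and satisfies $\|v_0\|_{H^5}\lesssim\varepsilon$. In the new labels the data are
$$\eta_0^a=\eta_0\circ\Psi_a-(a,0),\qquad v_0^a=v_0\circ\Psi_a .$$
For $f\in H^5$ and $a,b$ in the unit ball of $H^2(\T)$, we have
\begin{equation}\label{comp}
\|\nabla^2(f\circ\Psi_a)\|_{\cH^2}\lesssim\|f\|_{H^5},\qquad\|\nabla^2(f\circ\Psi_a-f\circ\Psi_b)\|_{\cH^2}\lesssim\|f\|_{H^5}\|a-b\|_{H^2}.
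\end{equation}
Indeed, $\Psi_a$ is a translation on each slice, and the difference of two translations costs one horizontal derivative. By the chain rule it is then enough to know that $\nabla^2f\in\cH^3$, $\nabla_hf\in\cL^3$, $a'\in L^\infty$ and $a''\in L^2$.

\emph{Step 2. The fixed point.} For $\eta\in\cX$ define
$$a[\eta]=\Pi\eta_{0,h}-\Pi\eta_h(0,\cdot).$$
This function has mean zero and depends affinely on $\eta$, with $\|a[\eta]\|_{H^2}\lesssim\varepsilon+\|\eta\|_\cX$. Let $\zeta$ be given by Lemma \ref{linear} with
$$\zeta_0=P\eta_0^{a[\eta]},\qquad\zeta_1=Pv_0^{a[\eta]},\qquad g=g[\eta],\qquad G=G[\eta]+Dw[\eta].$$
Set $\Phi(\eta)=\zeta+w[\eta]$. The term $(a,0)$ does not contribute to $\tilde\zeta_0$. Hence Lemmas \ref{key} and \ref{linear} and (\ref{comp}) give, for small $\eta,\eta'$,
\begin{align*}
\|\Phi(\eta)\|_\cX&\le C_1\big(\varepsilon+\|\eta\|_\cX^2\big),\\
\|\Phi(\eta)-\Phi(\eta')\|_\cX&\le C_1\big(\varepsilon+\|\eta\|_\cX+\|\eta'\|_\cX\big)\|\eta-\eta'\|_\cX .
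\end{align*}
If $\varepsilon_0$ is small, $\Phi$ is a contraction of the closed ball of radius $2C_1\varepsilon$. Let $\eta$ be its fixed point, and let $a=a[\eta]$ and $X=\mathrm{id}+\eta$.

\emph{Step 3. The fixed point solves (\ref{lag}).} We have $P\eta=\zeta$ and $\dv\eta=Q[\eta]$, so $\det\nabla X=1$. Since $\nabla\eta$ is continuous and uniformly small, $X(t)$ is a volume preserving $C^1$ diffeomorphism, and $A=(\nabla X)^{-\top}$.

The field $w_{tt}-\Delta w_t$ is a gradient. Therefore (\ref{lin}) and (\ref{pull}) give $P(\nabla X^\top\mathcal{E})=0$. This means that $\nabla X^\top\mathcal{E}=-\nabla p+c(t)$ for a periodic function $p$ and a constant vector $c(t)$, that is,
$$\mathcal{E}+A\nabla p=Ac .$$
Integrate this over $\T^d$. The integral of $\mathcal{E}$ vanishes because $\eta$ has mean zero. That of $A\nabla p$ vanishes by the Piola identity. The mean of the cofactor matrix $A$ is $I$. Hence $c=0$ and (\ref{lag}) holds.

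We next check the initial conditions. The nonzero horizontal modes of $P\eta(0)$ and $P\eta_0^a$ agree by construction. Their horizontal means agree by the definition of $a$. Both $\eta(0)$ and $\eta_0^a$ have mean zero and satisfy the volume constraint. So their difference $e$ satisfies
$$e=\nabla\Delta^{-1}\big(Q[\eta(0)]-Q[\eta_0^a]\big).$$
Thus $\|\nabla e\|_{L^2}\lesssim\varepsilon\|\nabla e\|_{L^2}$, and $e=0$. Likewise $e'=\eta_t(0)-v_0^a$ has mean zero and $Pe'=0$. Both $\eta_t(0)$ and $v_0^a$ are annihilated by $\dv(A(0)^\top\,\cdot\,)$, so
$$e'=\nabla\Delta^{-1}\dv\big((I-A(0)^\top)e'\big).$$
By smallness, $e'=0$.

\emph{Step 4. The estimates.} Define $u$ and $B$ by $u\circ X=\eta_t$ and $B\circ X=\bar B+D\eta$. By Steps 1 and 3 they solve (\ref{mhd}) with data $(u_0,B_0)$. We have
$$(B-\bar B)\circ X=D\eta+\bar B(z)-\bar B(z+\eta_d).$$
Consequently, at corresponding points,
\begin{gather*}
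|B-\bar B|\lesssim|D\eta|+|\eta_d|,\qquad|\nabla(B-\bar B)|\lesssim|\nabla D\eta|+|\eta_d|+|\nabla\eta_d|,\\
|\nabla u|\lesssim|\nabla\eta_t|,\qquad|\nabla^2u|\lesssim|\nabla^2\eta_t|+|\nabla^2\eta||\nabla\eta_t| .
\end{gather*}
The bound on $\nabla\eta$ in $W^1_{1/8}(\cL^2)$ gives (\ref{r2}). The bounds on $\nabla^2\eta$ and $\eta_{tt}$ give (\ref{r1}) and the velocity part of (\ref{r3}). For the magnetic part of (\ref{r3}), recall that
$$D\eta,\ \nabla_h\eta_d\in W^0_{3/4}(L^2),\qquad\nabla D\eta,\ \nabla\eta_d\in W^0_{1/2}(L^2),$$
with norms $O(\varepsilon)$. In addition, $\Pi\eta_d=\Pi w_d$ is $O(\varepsilon^2)$ in $W^0_{7/8}(L^2)$ by (\ref{wb}). This proves (\ref{r3}).

\emph{Step 5. Smoothness and uniqueness.} Let $(u',B')$ be the solution of Theorem \ref{local}. The solution constructed above satisfies
$$u_t,\ \nabla^2u,\ B_t\in L^2_{loc}([0,\infty);L^2),\qquad B\in L^\infty([0,\infty);H^1\cap L^\infty).$$
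This justifies the usual energy estimate for the difference:
$$\frac{d}{dt}\|(u-u',B-B')\|_{L^2}^2\lesssim\|(\nabla u',\nabla B')\|_{L^\infty}\|(u-u',B-B')\|_{L^2}^2 .$$
So the two solutions coincide on $[0,T^*)$. On that interval, the standard product and commutator estimates give
\begin{multline*}
\frac12\frac{d}{dt}\|(u,B)\|_{H^3}^2+\|\nabla u\|_{H^3}^2\\
\lesssim\|\nabla u\|_{L^\infty}\|(u,B)\|_{H^3}^2+\|B\|_{L^\infty}\|B\|_{H^3}\|\nabla u\|_{H^3}.
\end{multline*}
By (\ref{r2}), Young's inequality and Gronwall's lemma, the $H^3$ norm stays bounded on bounded time intervals. Hence $T^*=\infty$, and the theorem is proved.
\hfill$\square$

\end{document}
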